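# ENDOSCOPIC CHARACTER IDENTITIES AND MULTIPLICITY ONE FOR ARTHUR PACKETS OF METAPLECTIC GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Arthur packets of $Mp(2n,\mathbb R)$ are multiplicity free. We also prove that, over $\mathbb R$ and $\mathbb C$, the Arthur packets of $Mp(2n)$ and their characters are obtained from those of split odd orthogonal groups by theta correspondence in the stable range. Multiplicity one for the Arthur packets of $SO(p,q)$, $p+q$ odd, follows.

## 1. INTRODUCTION

Let $F$ be a local field of characteristic $0$. The $L$-packets of the metaplectic group $\tilde G_n$ of rank $n$ were constructed by theta correspondence in [AB98, GS12]. Building on work of Adams and Renard over $\mathbb R$, C. Luo [Luo20] proved that the tempered packets satisfy the character identities of W.-W. Li's endoscopy [Li11].

Li [Li24] then treated all Arthur parameters. He defined the packets by the character identities, and showed that the resulting coefficients are non-negative integers. His packets are therefore multisets, with no independent description. A full analogue of Luo's theorem needs two more statements, and both questions are raised in [Li24]:

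- the packets are multiplicity free;
- the packets are given by theta correspondence, as predicted by Adams [Ada89].

For $p$-adic $F$, J. Chen [JCh26] recently proved the first statement, and also Adams' conjecture for lifts to orthogonal groups of large rank. Li proved the first statement for $F=\mathbb C$, and for quadratic unipotent parameters over $\mathbb R$. For real classical groups, multiplicity one is a stated aim of the work of Moeglin and Renard. They obtained it for unitary groups [MR19], and for orthogonal and symplectic groups under a regularity condition [MR20].

We settle the archimedean case. Write $H_n$ for the split group $SO(2n+1)$, and $S\Theta_\psi$ for Arthur's stable character.

**Main Theorem.** *Let $\psi$ be an Arthur parameter of $\tilde G_n$ over $F$, with component group $A_\psi$.*

*(i) There is a finite **set** $\Pi_\psi$ of irreducible unitary genuine representations, with characters $\langle\cdot,\pi\rangle$ of $A_\psi$, having the following property. If $s$ centralizes $\psi$, $s^2=1$, and $\psi',\psi''$ are the $+1$ and $-1$ eigenspaces of $s$, then*
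$$\mathrm{Trans}(S\Theta_{\psi'}\otimes S\Theta_{\psi''})=\epsilon(1/2,\psi''|_{WD_F})\sum_{\pi\in\Pi_\psi}\langle s\,s_\psi,\pi\rangle\,\Theta_\pi .$$

*(ii) Let $F=\mathbb R$ or $\mathbb C$, let $r>2n+1$, and put $\psi^+=\psi\oplus(1\boxtimes S_{2r-2n})$. The theta lift $\theta$ to $H_r$ is a bijection from $\Pi_\psi$ onto Arthur's packet $\Pi_{\psi^+}$, and $\langle s,\theta(\pi)\rangle=\langle s,\pi\rangle$ for all $s\in A_\psi$.*

The new assertions are (i) for $F=\mathbb R$, and (ii). The other cases of (i) are those quoted above.

**Corollary.** *The Arthur packets of the real groups $SO(p,q)$, $p+q$ odd, are multiplicity free.*

Like [Luo20] and [Li24], we rely on Arthur's classification [Art13, AGIKMS], and hence on the twisted weighted fundamental lemma assumed there. We do not treat symplectic or even orthogonal groups, nor (ii) for $r\le 2n+1$.

Sections 2 and 3 collect results on packets and theta lifts. Section 4 proves (ii) by comparing two multiplicity formulas. This follows Gan–Ichino [GI18], with an auxiliary place forcing square-integrability as in Chen–Zou [CZ21].

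Part (i) is proved by induction, always working on a block of $\psi$ that carries the largest coordinate of the infinitesimal character. Section 5 lowers a unipotent block, using a symmetry of the packet that comes from the determinant of an orthogonal group. Section 6 removes a discrete block. Translating from a very regular parameter is the strategy of Moeglin–Renard [MR20, MRt], and the use of differential operators to control translation goes back to Vogan [Vog88]. The new point is that, for this choice of block, the relevant nilpotent orbit of $\mathfrak{sp}(2n)$ has normal closure, so translation creates no multiplicities. Section 7 completes the proof.

## NOTATIONS AND FACTS

- We fix an additive character of $F$. The group $\tilde G_n$ is the eightfold cover of $Sp(W)$, $\dim W=2n$, and its representations are genuine. Normalized parabolic induction is written $\times$ and $\rtimes$. We identify virtual representations with their characters.
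- An Arthur parameter is a symplectic representation of $WD_F\times SL_2(\mathbb C)$, bounded on $W_F$. We write $S_b$ for the irreducible representation of $SL_2(\mathbb C)$ of dimension $b$, and $s_\psi=\psi(1,-1)$. The associated $L$-parameter is $\phi_\psi$. We say that $\psi$ has *good parity* if all its irreducible summands are symplectic.
- $\pi(\phi,\eta)$ and $\sigma(\phi,\eta)$ are the irreducible representations of $\tilde G_n$ and $H_n$ with enhanced $L$-parameter $(\phi,\eta)$.
- Over $\mathbb R$, $\delta_t$ is induced from the character $(z/|z|)^t$ of $W_{\mathbb C}$. Thus $\delta_0=1\oplus\mathrm{sgn}$. A parameter of good parity is a sum of *blocks* $\delta_t\boxtimes S_a$ ($t\geq0$, $t+a$ even) and $\chi\boxtimes S_{2k}$ ($\chi=1$ or $\mathrm{sgn}$).
- The infinitesimal character of such a parameter consists of $n$ positive elements of $\frac12+\mathbb Z$, its *coordinates*. The block $\delta_t\boxtimes S_a$ contributes the absolute values of $A,A-1,\dots,B$, where $A=\frac{t+a-1}2$ and $B=\frac{t-a+1}2$. The block $\chi\boxtimes S_{2k}$ contributes $k-\frac12,\dots,\frac12$. The *top* of a block is its largest coordinate.
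- Over a number field $\dot F$, $m(\pi)$ and $m_{disc}(\pi)$ are the multiplicities of $\pi$ in the spaces of automorphic forms and of square-integrable automorphic forms.

## 2. ARTHUR PACKETS AND MULTIPLICITY FORMULA

**2.1. Local packets.** The character $S\Theta_\psi$ is determined by the fact that it transfers to the twisted character of the representation $\pi^{GL}_\psi$ of $GL_{2n}(F)$. For an $L$-parameter $\phi$, we define $S\Theta_\phi$ in the same way from the standard module. By [Li24], there are unitary representations $\pi_{\psi,\eta}$ of finite length, for $\eta\in\hat A_\psi$, such that
$$\epsilon(1/2,\psi''|_{WD_F})\,\mathrm{Trans}(S\Theta_{\psi'}\otimes S\Theta_{\psi''})=\sum_\eta\eta(s\,s_\psi)\,\pi_{\psi,\eta}.$$
Arthur defines $\sigma_{\psi,\eta}$ for $H_n$ similarly, with $\eta$ trivial on the centre. For either group, put
$$\mu_\psi(\pi,s)=\sum_\eta\eta(s)\,[\pi_{\psi,\eta}:\pi],\qquad \mu_\psi(\pi)=\mu_\psi(\pi,1),\qquad \Pi_\psi=\sum_\pi\mu_\psi(\pi)\,\pi .$$
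Part (i) of the Main Theorem says that $\mu_\psi\le1$.

Let $\psi^{od}$ and $\psi^{ev}$ collect the summands $\rho\boxtimes S_b$ with $b$ odd and even. Taking $s=s_\psi$ gives
$$\Pi_\psi=\pm\,\mathrm{Trans}(S\Theta_{\psi^{od}}\otimes S\Theta_{\psi^{ev}}).\tag{1}$$
Interchanging the two factors translates the transfer by a central element [Li11]. This does not change the absolute values of the coefficients.

Transfer preserves infinitesimal characters and commutes with parabolic induction up to sign [Li19]. So by [Luo20], $\mathrm{Trans}(S\Theta_{\phi'}\otimes S\Theta_{\phi''})$ is a combination of standard modules with parameter $\phi'\oplus\phi''$.

The following facts hold for both $\tilde G_n$ and $H_n$ [Art13, Li24].

**(P1)** If $\psi=\psi_1\oplus\psi_0\oplus\psi_1^\vee$, where $\psi_0$ is the good parity part, then $\pi_{\psi,\eta}=\pi^{GL}_{\psi_1}\rtimes\pi_{\psi_0,\eta}$.

**(P2)** The representation with enhanced parameter $(\phi_\psi,1)$ occurs exactly once in $\Pi_\psi$, with trivial character.

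**(P3)** Let $F$ be $p$-adic and let $\psi$ be *anti-tempered*, that is, trivial on the $SL_2$ of $WD_F$. Let $\hat\psi$ be the tempered parameter obtained by exchanging the two copies of $SL_2$. Then $\Pi_\psi$ is multiplicity free and consists of the Aubert duals $\hat\pi_0$ of the members $\pi_0$ of $\Pi_{\hat\psi}$. Moreover $\langle\cdot,\hat\pi_0\rangle=c_\psi\langle\cdot,\pi_0\rangle$ for a character $c_\psi$ independent of $\pi_0$.

For $\tilde G_n$, (P3) follows from the case of $H_n$ [AGIKMS], since the Aubert involution commutes with transfer up to sign [FCh24]. Indeed (1) identifies the packet, and comparing coefficients for the other $s$ identifies the characters.

**2.2. Multiplicity formula.** Let $\Psi=\bigoplus_i\tau_i\boxtimes S_{b_i}$ be a discrete global parameter. Its group $A_\Psi$ has basis $(a_i)$ over $\mathbb Z/2$. The discrete spectrum of either group is the sum of the near equivalence classes of such $\Psi$. For $\pi$ in the class of $\Psi$, we have [Art13, GI18, Li24]
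$$m_{disc}(\pi)=|A_\Psi|^{-1}\sum_{s\in A_\Psi}\epsilon_\Psi(s)\prod_v\mu_{\Psi_v}(\pi_v,s).$$
For $H_n$, one has $\epsilon_\Psi(a_i)=\prod_{j\ne i}\epsilon(1/2,\tau_i\times\tau_j)^{\min(b_i,b_j)}$. For $\tilde G_n$, this is multiplied by $\epsilon(1/2,\tau_i)^{b_i}$. Hence, if $2k>2n$, the character $\epsilon_\Psi$ of $\tilde G_n$ is the restriction to $A_\Psi$ of the character $\epsilon_{\Psi\oplus1\boxtimes S_{2k}}$ of $H_{n+k}$.

Let $w$ be a finite place. We call $\Psi$ *$w$-discrete* if:

- every $\Psi_v$ is bounded, and is anti-tempered when $v$ is finite;
- the $\tau_{i,w}\boxtimes S_{b_i}$ are irreducible and pairwise distinct.

By (P3), the members of $\Pi_{\Psi_w}$ are then Aubert duals of discrete series. Each character of $A_\Psi$ (trivial on the centre, for $H_n$) belongs to exactly one of them. Fixing $\pi_v$ for all $v\ne w$, Fourier inversion gives
$$\sum_{\pi_w\in\Pi_{\Psi_w}}\langle s,\pi_w\rangle\,m_{disc}(\pi)=\epsilon_\Psi(s)\prod_{v\ne w}\mu_{\Psi_v}(\pi_v,s).\tag{2}$$

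**2.3. Globalization.** Take $\dot F=\mathbb Q$ if $F=\mathbb R$, and $\dot F=\mathbb Q(i)$ if $F=\mathbb C$. Fix a finite place $w\nmid2$.

**Lemma 2.3.1.** *Let $\psi',\psi''$ be parameters of good parity over $F$. There is a $w$-discrete $\Psi=\Psi'\oplus\Psi''$ with $\Psi'_\infty=\psi'$ and $\Psi''_\infty=\psi''$, such that $\Psi'_w$ and $\Psi''_w$ have no common $W_{\dot F_w}$-constituent and neither contains the trivial character.*

*Proof.* In each of $\psi'$ and $\psi''$, group the summands $\chi\boxtimes S_b$ with the same $b$ in pairs. At most one is left over for each $b$. Globalize the remaining $\chi$ by quadratic characters whose component at $w$ is $\chi_1$ for $\psi'$ and $\chi_2$ for $\psi''$. Here $\chi_1\ne\chi_2$ are fixed non-trivial quadratic characters.

All other summands are of the form $\rho\boxtimes S_b$ with $\rho=\delta_t$ or $\rho=\chi\oplus\chi$. Choose a quadratic extension $E/\dot F$ inert at $w$, which is imaginary in the first case and split at $\infty$ in the second. Choose a Hecke character $\xi$ of $E$ such that $\xi|_{\mathbb A^\times}=\eta_{E/\dot F}^b$, such that $\xi_\infty$ induces $\rho$, and such that $\xi_w$ has large conductor. One can take $\xi=\xi_0\xi_1/\xi_1^c$. Here $\xi_0$ is any unitary character with the required restriction, and $\xi_1$ is prescribed at $\infty$ and on the units at $w$, with ramification allowed elsewhere.

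The automorphic induction of $\xi$ has the required parity. Its local parameters are bounded and trivial on $SL_2$. By taking distinct large conductors, we make the components at $w$ irreducible and distinct. $\square$

## 3. THETA CORRESPONDENCE

**3.1. The stable range.** We use two kinds of dual pairs $(G,G')$, with $G$ the smaller member.

- Case I: $G=\tilde G_n$ and $G'=H_{n+k}$, with $k>n+1$.
- Case II: $G=O(V)$ with $\dim V=2m+1$, and $G'=\tilde G_{m+k}$, with $k>m+1$.

In Case I we use the split tower of [GS12], and restrict lifts to the special orthogonal group. We write $\Theta$ for the big theta lift and $\theta$ for its irreducible quotient.

**Theorem 3.1.1** (Howe, J.-S. Li [How81, JLi89a, JLi89b, JLi97]; see also [GI18, §2]).

*(a) Locally, $\theta$ maps irreducible unitary representations injectively to irreducible unitary representations. In Case II, the lift also determines $V$.*

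*(b) For an irreducible unitary representation $\pi$ of $G(\mathbb A)$,*
$$m_{disc}(\pi)\le m_{disc}(\theta\pi)\le m(\theta\pi)\le m(\pi).$$

*(c) Suppose that $\pi'$ occurs in the discrete spectrum of $G'$, and that almost all $\pi'_v$ are lifts of unitary representations. Then $\pi'=\theta(\pi)$ for a unitary $\pi$. In Case II, the local spaces have dimension $2m+1$, and the conclusion includes the existence of $V$ over $\dot F$.*

We also use two standard facts. In both, $\chi_V$ is a quadratic character, trivial in Case I.

**(E)** Let $0\le k'<k$. Suppose that the lift $\theta'(\pi)$ to the member of the tower indexed by $k'$ is non-zero. Evaluation at $0$ in the mixed model gives a non-zero map $\Theta(\pi)\to Z\rtimes\theta'(\pi)$. Here $Z$ is the character of $GL_{k-k'}$ that embeds in
$$\chi_V|\cdot|^{-(k-1/2)}\times\cdots\times\chi_V|\cdot|^{-(k'+1/2)}.$$

**(K)** ([Kud86]; see also [AG17, §5].) Let $F$ be $p$-adic, and let $\pi\hookrightarrow\tau_1\times\cdots\times\tau_t\rtimes\pi_c$ with all factors supercuspidal. Then $\Theta(\pi_c)$ is irreducible. The supercuspidal support of $\theta(\pi)$ consists of the $\tau_i\chi_V$ and the support of $\theta(\pi_c)$. If the exponents of the $\tau_i$ have absolute value less than $k+\frac12$, then
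$$\theta(\pi)\hookrightarrow\tau_1\chi_V\times\cdots\times\tau_t\chi_V\rtimes\theta(\pi_c).$$

**Lemma 3.1.2.** *Let $\pi$ be as in Theorem 3.1.1(b). Suppose that $\theta(\pi_w)$ is the Aubert dual of a discrete series, and that the exponents in its supercuspidal support have absolute value at most $k-\frac12$. Then $m_{disc}(\pi)=m_{disc}(\theta\pi)$.*

*Proof.* Take any embedding of $\pi_w$ as in (K). The bound on the exponents holds by the assertion on supports, so the $\tau_i\chi_V$ begin a Jacquet module of $\theta(\pi_w)$.

By Casselman's criterion and Aubert duality, the central exponents of $\theta(\pi_w)$ along maximal parabolic subgroups are strictly negative. Hence the same is true of $\pi_w$.

Constant terms of automorphic forms in $\pi$ factor through the Jacquet modules of $\pi_w$. So these forms are square-integrable by Langlands' criterion [MW95, I.4.11]. Thus $m(\pi)=m_{disc}(\pi)$, and Theorem 3.1.1(b) gives the result. $\square$

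**3.2. Anti-tempered packets.**

**Lemma 3.2.1.** *In Case I, let $F$ be $p$-adic and $\psi$ anti-tempered. Put $\psi^+=\psi\oplus1\boxtimes S_{2k}$.*

*(a) We have $\theta(\pi(\phi_\psi,1))=\sigma(\phi_{\psi^+},1)$.*

*(b) Suppose that $\psi=\psi'\oplus\psi''$ is multiplicity free and of good parity. Suppose that $\psi''$ shares no $W_F$-constituent with $\psi'$ and does not contain the trivial character. Let $s$ be $1$ on $\psi'$ and $-1$ on $\psi''$. If $\pi\in\Pi_\psi$ and $\theta\pi\in\Pi_{\psi^+}$, then $\langle s,\pi\rangle=\langle s,\theta\pi\rangle$.*

*Proof.* (a) Let $\pi=\pi(\phi_\psi,1)$. Its lift to $H_n$ is $\sigma(\phi_\psi,1)$ by [GS12]. By (E) with $k'=0$, the representation $\theta\pi$ is a subquotient of the standard module of $(\phi_{\psi^+},1)$. It remains to see that it has the same Langlands exponents as this module.

As $\phi_\psi$ is trivial on $SL_2$, there is an embedding $\pi\hookrightarrow\tau_1\times\cdots\times\tau_t\rtimes\pi_c$ with exponents $y_1\le\cdots\le y_t\le0$. Here $\pi_c$ lifts in equal rank to a supercuspidal representation $\sigma_c$ of the split group. By (K) and (E),
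$$\theta\pi\hookrightarrow\tau_1\times\cdots\times\tau_t\times Z\rtimes\sigma_c .$$
The initial segment of $Z$ formed by the exponents $\le y_i$ is not linked with $\tau_i$, so it can be moved to the left of $\tau_i$. Do this for $i=t,\dots,1$. We obtain an embedding with all exponents in increasing order, and (a) follows from the Langlands classification.

(b) For $\sigma=\sigma(\phi,\eta)$, put $e(\sigma)=\eta(z)$. Here $z$ is $-1$ on the summands of $\phi$ built from $\rho|\cdot|^y$, with $y\in\mathbb R$ and $\rho$ a $W_F$-constituent of $\psi''$, and $z$ is $1$ on the other summands. By Moeglin's description of supercuspidal supports [Xu17], $e(\sigma)$ depends only on the support of $\sigma$.

Write $\pi=\hat\pi_0$ and $\theta\pi=\hat\sigma_0$ as in (P3). By (K), $\theta\pi_0$ and $\sigma_0$ have the same support. By [AG17, Theorems 4.3 and 4.5], the lift of $\pi_0$ retains its character on the summands $\rho\boxtimes S_b$ with $\rho\neq1$. Therefore
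$$\langle s,\pi_0\rangle=e(\theta\pi_0)=e(\sigma_0)=\langle s,\sigma_0\rangle .$$
So $\langle s,\pi\rangle\langle s,\theta\pi\rangle=c_\psi(s)c_{\psi^+}(s)$ is independent of $\pi$. It equals $1$ by (a) and (P2). $\square$

**3.3. Unitary induction.** We extend $\theta$ additively to unitary representations of finite length.

**Lemma 3.3.1.** *In Case I, let $F$ be archimedean. For irreducible unitary representations $\tau$ of $GL_a(F)$ and $\pi_0$ of $\tilde G_{n-a}$, we have $\theta(\tau\rtimes\pi_0)\simeq\tau\rtimes\theta(\pi_0)$.*

*Proof.* Let $\omega$ be the Weil representation. By [JLi89a], $\theta(\pi)$ is the completion of $\omega\otimes\bar\pi$ for the form
$$\int\langle\omega(g)f,f'\rangle\overline{\langle\pi(g)v,v'\rangle}\,dg .$$
The coefficients of $\omega$ are dominated by an integrable function that is bi-invariant under a maximal compact subgroup.

Let $P=MN$ be the inducing parabolic subgroup, and put $\varrho=\tau\boxtimes\pi_0$. A dense set of vectors of $\mathrm{Ind}\,\varrho$ is obtained by averaging vectors of $\varrho$ against test functions. Moving the test functions onto $f$ and $f'$, we see that $\theta(\mathrm{Ind}\,\varrho)$ is the completion of $\omega\otimes\bar\varrho$ for
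$$\int_M\int_N\langle\omega(nm)f,f'\rangle\,\overline{\langle\varrho(m)u,u'\rangle}\,\delta_P(m)^{-1/2}\,dn\,dm .\tag{3}$$

Write $G'=SO(V)$, and realize $\omega$ on vector-valued Schwartz functions on $V^a$. Integration over the centre of $N$ gives the invariant measure on the $a$-tuples that span an isotropic $a$-plane [Wei65]. These tuples form a single orbit $Q^1\backslash G'$. Here $Q=GL_a\ltimes Q^1$ is a parabolic subgroup with Levi factor $GL_a\times SO(V_0)$.

Integration over the rest of $N$ is evaluation at $0$ in the mixed model for $Q$. We thus obtain a map $\mathrm{ev}$ from $\omega$ onto the Weil representation of $\tilde G_{n-a}\times SO(V_0)$, with
$$\int_N\langle\omega(n)f,f'\rangle\,dn=\int_{Q^1\backslash G'}\langle\mathrm{ev}(\omega(h)f),\mathrm{ev}(\omega(h)f')\rangle\,dh .$$
Consider the section
$$h\mapsto\int_{GL_a}\mathrm{ev}(\omega(m,h)f)\otimes\bar\varrho(m)u\;\delta_P(m)^{-1/2}dm ,$$
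with values in $\bar\tau\otimes\theta(\pi_0)$. This is a Godement–Jacquet integral with factor $|\det m|^{k+a/2}$. It converges absolutely because $k>n\geq a$, as do the other integrals.

Substituting in (3) and integrating over $Sp(2n-2a)$, we find that (3) is the inner product of two such sections in $\tau^{\vee}\rtimes\theta(\pi_0)\simeq\tau\rtimes\theta(\pi_0)$. These sections span a dense subspace, as one sees by taking $f$ supported on linearly independent tuples. $\square$

## 4. COMPARISON OF PACKETS: ARCHIMEDEAN CASE

**4.1. Proof of (ii).** We prove that, for $F$ archimedean and $k=r-n$,
$$\theta(\pi_{\psi,\eta})=\sigma_{\psi^+,\eta}\qquad(\eta\in\hat A_\psi).\tag{4}$$
Here $A_\psi$ is identified with $A_{\psi^+}$ modulo the centre. By (P1) and Lemma 3.3.1, we may assume that $\psi$ has good parity.

Fix an involution $s$ centralizing $\psi$. Take $\Psi=\Psi'\oplus\Psi''$ from Lemma 2.3.1, and view $s$ as the element of $A_\Psi$ that is $-1$ on $\Psi''$. Then $\Psi^+=\Psi\oplus1\boxtimes S_{2k}$ is also $w$-discrete. For $v\ne\infty,w$, put $\pi_v=\pi(\phi_{\Psi_v},1)$. By (P2) and Lemma 3.2.1(a), both $\pi_v$ and $\theta\pi_v$ contribute the factor $1$ to (2).

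Let $\sigma_\infty\in\Pi_{\psi^+}$. By (2), it is a component of a discrete automorphic representation whose components outside $\infty$ and $w$ are the $\theta\pi_v$. By Theorem 3.1.1(c), every such automorphic representation is a theta lift. In particular $\sigma_\infty$ is a theta lift.

Now fix a unitary $\pi_\infty$ and let $\pi_w$ vary. If either $m_{disc}(\pi)$ or $m_{disc}(\theta\pi)$ is non-zero, then $m_{disc}(\theta\pi)\neq0$, so $\theta\pi_w\in\Pi_{\Psi^+_w}$. Lemma 3.1.2 then shows that the two multiplicities are equal. Hence $\pi_w\in\Pi_{\Psi_w}$, and $\langle s,\pi_w\rangle=\langle s,\theta\pi_w\rangle$ by Lemma 3.2.1(b).

So the sums (2) for $\Psi$ and $\Psi^+$ agree term by term. Their sign characters agree by §2.2. We conclude that
$$\mu_\psi(\pi_\infty,s)=\mu_{\psi^+}(\theta\pi_\infty,s).$$
Every element of $A_\psi$ is the image of an involution, so (4) follows. $\square$

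**4.2. The determinant symmetry.** From now on $F=\mathbb R$.

**Proposition 4.2.1.** *Let $\psi_0$ have good parity and dimension $2m$. Put $\psi=\psi_0\oplus\chi\boxtimes S_{2K}$ with $K>m+1$. Every member of $\Pi_\psi$ is $\theta(\sigma)$ for a unitary representation $\sigma$ of some $O(V)$ with $\dim V=2m+1$, and*
$$\mu_\psi(\theta(\sigma))\le\mu_\psi(\theta(\sigma\otimes\det)).$$

*Proof.* Apply Lemma 2.3.1 with $\psi'=\psi_0$ and $\psi''=\chi\boxtimes S_{2K}$, so that $\Psi''=\zeta\boxtimes S_{2K}$. Let $\pi_\infty\in\Pi_\psi$, and put $\pi_v=\pi(\phi_{\Psi_v},1)$ for $v\ne\infty,w$. By (2),
$$\mu_\psi(\pi_\infty)=\sum_{\pi_w}m_{disc}(\pi).$$
At an unramified place, $\pi_v$ is the lift of the spherical member of the packet of $\Psi'_v\otimes\zeta_v$. So every $\pi$ contributing to the sum is $\theta(\sigma)$ in Case II, by Theorem 3.1.1(c).

Fix a finite place $u\ne w$. The components $\sigma_\infty$ and $\sigma_u$ do not depend on $\pi_w$, by Theorem 3.1.1(a). The character $\det_\infty\det_u$ is automorphic. Put $\sigma'=\sigma\otimes\det_\infty\det_u$. Lemma 3.1.2 gives
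$$m_{disc}(\theta\sigma)=m_{disc}(\sigma)=m_{disc}(\sigma')=m_{disc}(\theta\sigma').$$
Summing over $\pi_w$ and applying (2) again, we obtain
$$\mu_\psi(\pi_\infty)\le\mu_\psi(\theta\sigma'_\infty)\,\mu_{\Psi_u}(\theta\sigma'_u).$$
The last factor is at most $1$ by (P3). $\square$

## 5. TRANSFER OF REAL CHARACTERS: UNIPOTENT BLOCKS

**5.1. The leading exponent.** Consider an infinitesimal character $(x,\lambda')$, where $x$ is larger than every coordinate of $\lambda'$. Take the normalized Jacquet module $H_0(\mathfrak n,\cdot)$ for the Levi subgroup $GL_1\times\tilde G_{n-1}$. Let $J_\chi$ be its generalized $\chi|\cdot|^{-x}$-eigenspace.

No exponent is smaller than $-x$. So by [HS83], the corresponding higher homology vanishes, $J_\chi$ is exact, and it can be read off from characters. The induced character formula shows that $J_{\chi'}(\chi|\cdot|^{-x}\rtimes\pi')$ is $\pi'$ if $\chi'=\chi$, and is $0$ otherwise.

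It follows that, for irreducible $\pi'$, the representation $\chi|\cdot|^{-x}\rtimes\pi'$ has a unique irreducible submodule $L_\chi(\pi')$. Its $L$-parameter is that of $\pi'$ with $\chi|\cdot|^{\pm x}$ added. The other constituents lie in the group $\mathcal N$ spanned by the irreducible representations whose parameters contain no character of exponent $\pm x$. Standard modules with such parameters also lie in $\mathcal N$, by the Langlands order. The same statements hold for $GL_N(\mathbb R)$, at each of the two ends separately.

**Lemma 5.1.1.** *Let $\psi_k=\psi_0\oplus\chi\boxtimes S_{2k}$ have good parity, and suppose that all coordinates of $\psi_0$ are less than $x=k-\frac12$. Then $\mu_{\psi_k}(L_{\chi'}(\pi'))$ equals $\mu_{\psi_{k-1}}(\pi')$ if $\chi'=\chi$, and equals $0$ otherwise.*

*Proof.* The representation
$$\chi|\cdot|^{-x}\times\pi^{GL}_{\psi^{ev}_{k-1}}\times\chi|\cdot|^{x}$$
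contains $\pi^{GL}_{\psi_k^{ev}}$ once. The parameter of any other constituent lacks a character of exponent $x$, or lacks one of exponent $-x$. If the constituent is self-dual, it lacks both.

Take twisted characters and expand in twisted standard characters. Every self-dual parameter with this infinitesimal character is symplectic. We obtain
$$S\Theta_{\psi_k^{ev}}=\pm\,\chi|\cdot|^{-x}\rtimes S\Theta_{\psi^{ev}_{k-1}}+\sum_\phi n_\phi\,S\Theta_\phi ,$$
where no $\phi$ contains a character of exponent $\pm x$. By (1) and §2.1,
$$\Pi_{\psi_k}\equiv\pm\,\chi|\cdot|^{-x}\rtimes\Pi_{\psi_{k-1}}\pmod{\mathcal N}.$$
The sign is $+$ by positivity. $\square$

**5.2. Lowering the block.**

**Proposition 5.2.1.** *In the situation of Lemma 5.1.1, if $\Pi_{\psi_{k-1}}$ is multiplicity free, then so is $\Pi_{\psi_k}$.*

*Proof.* By Lemma 5.1.1, every multiplicity in $\Pi_{\psi_k}$ is also a multiplicity in $\Pi_{\psi_K}$, for each $K\ge k$. Take $K$ large. By Proposition 4.2.1, a member of $\Pi_{\psi_K}$ is of the form $\theta(\sigma)$, and replacing $\sigma$ by $\sigma\otimes\det$ does not decrease its multiplicity.

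By [AB98], one of $\sigma$ and $\sigma\otimes\det$ has a non-zero lift to $\tilde G_m$, where $2m=\dim\psi_0$. We may assume that it is $\sigma$. Then $\sigma$ also has a non-zero lift $\pi'$ to $\tilde G_{m+k-1}$.

As $\sigma$ is unitary and we are in the stable range, $\Theta(\sigma)$ is irreducible [LM15, Theorem A]. So (E) gives
$$\theta(\sigma)\hookrightarrow\chi_V|\cdot|^{-(K-1/2)}\times\cdots\times\chi_V|\cdot|^{-(k-1/2)}\rtimes\pi'.$$
By §5.1, this means that $\theta(\sigma)=L_{\chi_V}\cdots L_{\chi_V}(\pi')$. Repeated use of Lemma 5.1.1 gives $\mu_{\psi_K}(\theta\sigma)\le\mu_{\psi_{k-1}}(\pi')\le1$. $\square$

## 6. TRANSFER OF REAL CHARACTERS: DISCRETE BLOCKS

This section proves the following result. The case $t=0$ is included.

**Proposition 6.0.1.** *Let $\psi=\delta_t\boxtimes S_a\oplus\psi_0$ have good parity, and suppose that no coordinate of $\psi_0$ exceeds $A=\frac{t+a-1}2$. If $\Pi_{\psi_0}$ and $\Pi_{\psi_0\otimes\mathrm{sgn}}$ are multiplicity free, then so is $\Pi_\psi$.*

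For $j\geq0$, put $\psi(j)=\delta_{t+2j}\boxtimes S_a\oplus\psi_0$. Its infinitesimal character is
$$\lambda_j=(A+j,\dots,B+j,\nu),$$
where $\nu_1\ge\cdots\ge\nu_{n-a}$ are the coordinates of $\psi_0$. Let $T_j$ be the functor that tensors with $\wedge^aW_{\mathbb C}$ and then projects to $\lambda_j$.

Let $\psi'(j)$ be the one of $\psi(j)^{od}$, $\psi(j)^{ev}$ that contains the block, and let $\psi''$ be the other. Write $\psi'(j)=\delta_{t+2j}\boxtimes S_a\oplus\psi_0'$.

We write $\Theta^\natural$ for a character multiplied by the square root of the absolute Weyl discriminant. By the Weyl integration formula,
$$(\mathrm{Trans}\,S)^\natural(\tilde\delta)=\sum_\gamma\Delta(\gamma,\tilde\delta)\,S^\natural(\gamma).\tag{5}$$
The sum is over the decompositions $\delta=\delta'\oplus\delta''$ of the prescribed dimensions. In $\gamma=(\gamma',\gamma'')$, the eigenvalues other than $1$ are those of $\delta'$ and of $-\delta''$.

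**6.1. Translation and differential operators.** Let $\mathfrak g=\mathfrak{sp}(2n,\mathbb C)$. Let $Y$ be the variety of isotropic flags $E_a\subset E_{a+1}\subset\cdots\subset E_n$ in $W_{\mathbb C}$, where $\dim E_i=i$. The corresponding Levi subalgebra is $\mathfrak l=\mathfrak{gl}_a\times\mathfrak{gl}_1^{n-a}$.

Let $\mathcal D_j$ be the sheaf of twisted differential operators on $Y$ with parameter $\lambda_j$. Let $I_j$ be the kernel of $U(\mathfrak g)\to\Gamma(Y,\mathcal D_j)$.

**Lemma 6.1.1.** *The functor $T_j$ sends simple $U(\mathfrak g)/I_{j+1}$-modules to simple $U(\mathfrak g)/I_j$-modules or to zero. Non-isomorphic simple modules with non-zero images have non-isomorphic images.*

*Proof. Step 1: the map $U(\mathfrak g)\to\Gamma(Y,\mathcal D_j)$ is onto.* Let $\mathcal O$ be the nilpotent orbit of Jordan type $(2n-2a+2,2^{a-1})$. Its dimension is $2n^2-a^2+a=2\dim Y$.

Over $X\in\mathcal O$, the moment map of $T^*Y$ has exactly one point. Indeed $E_a$ must be $\ker X$, and $X$ is a regular nilpotent element on $E_a^\perp/E_a$. So $T^*Y\to\bar{\mathcal O}$ is proper and birational.

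The variety $\bar{\mathcal O}$ is normal by the criterion of Kraft–Procesi [KP82]. For a symplectic group, a minimal degeneration of type (e) requires two equal odd parts, whereas all our parts are even. Hence $S(\mathfrak g)\to\mathbb C[T^*Y]$ is onto. Passing to associated graded rings proves the claim, as in [BoBr82].

*Step 2: $\Gamma$ is exact on quasi-coherent $\mathcal D_j$-modules.* Let $\mathcal V_\beta$ be the homogeneous bundle with $\mathfrak l$-highest weight $\beta$. For a $\mathcal D_j$-module $\mathcal M$, the centre of $U(\mathfrak g)$ acts on $\mathcal M\otimes\mathcal V_\beta$ through $\lambda_j+\beta$. The splitting argument of Beilinson–Bernstein [BB81] therefore gives exactness, once we show the following: if $\beta$ is an $\mathfrak l$-dominant sum of positive roots and $\lambda_j+\beta$ is Weyl conjugate to $\lambda_j$, then $\beta=0$.

The first $a$ entries of $\lambda_j+\beta$ are strictly decreasing. They are at most $A+j$, which bounds the absolute values of all entries of $\lambda_j$. So $\beta_i\le0$ for $i\le a$. The partial sums of $\beta$ are non-negative, so these $\beta_i$ vanish. The remaining entries of $\lambda_j+\beta$ form a signed permutation of $\nu$, whose partial sums are at least those of $\nu$. As $\nu$ is dominant, $\beta=0$.

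By Steps 1 and 2, $\Gamma$ is a bijection from the simple $\mathcal D_j$-modules with non-zero sections onto the simple $U(\mathfrak g)/I_j$-modules.

*Step 3.* Let $\mathcal M$ be a $\mathcal D_{j+1}$-module. The sheaf $\mathcal M\otimes\wedge^aW_{\mathbb C}$ is filtered by sheaves $\mathcal M\otimes\mathcal V_\beta$. Each $\beta$ is $\mathfrak l$-dominant, has entries in $\{0,\pm1\}$, and has at most $a$ non-zero entries.

If $\lambda_{j+1}+\beta$ is conjugate to $\lambda_j$, then $\beta_1=-1$. This forces $\beta=(-1^a,0^{n-a})$, which occurs once and defines a line bundle $\mathcal L$. Hence $T_j\Gamma(\mathcal M)=\Gamma(\mathcal M\otimes\mathcal L)$. Tensoring with $\mathcal L$ is an equivalence from $\mathcal D_{j+1}$-modules to $\mathcal D_j$-modules, and the lemma follows. $\square$

**6.2. Translation of packets.**

**Lemma 6.2.1.** *(a) We have $\Pi_{\psi(j)}=T_j\Pi_{\psi(j+1)}$.*

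*(b) Let $j$ be large and $\pi\in\Pi_{\psi(j)}$. Translation of $\pi$ to the wall of any simple root of $\mathfrak{gl}_a$ gives zero.*

*Proof.* Let $e_i$ be the $i$-th elementary symmetric function of the eigenvalues, omitting the eigenvalue $1$ for orthogonal groups. On the pairs occurring in (5),
$$e_a(\delta)=\sum_i(-1)^{a-i}e_i(\gamma')\,e_{a-i}(\gamma'').$$
So (a) follows from (1), (5) and positivity, once we prove the following claim.

*For $i\le a$, consider the part of $e_i\cdot S\Theta_{\psi'(j+1)}$ in which all coordinates are at most $A+j$. It is $0$ if $i<a$, and is $\pm S\Theta_{\psi'(j)}$ if $i=a$.*

Let $\mathsf V$ be the standard representation of the general linear group. Let the outer automorphism act on $\wedge^i\mathsf V\otimes\wedge^i\mathsf V^*$ by exchanging the factors. The twisted character of this representation is $\pm e_i$ of the norm. Thus $e_i\cdot S\Theta_{\psi'(j+1)}$ transfers, up to sign, to the twisted character of
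$$\big(\pi^{GL}_{\delta_{t+2j+2}\boxtimes S_a}\times\pi^{GL}_{\psi_0'}\big)\otimes\wedge^i\mathsf V\otimes\wedge^i\mathsf V^*.\tag{6}$$

For every $t'\ge0$, the Speh representation $\pi^{GL}_{\delta_{t'}\boxtimes S_a}$ is cohomologically induced from a character of $GL_a(\mathbb C)$ [Vog86, §17]. The two factors $\mathfrak{gl}_a$ carry the segment of the block and its negative.

Restrict the finite-dimensional factor of (6) to the inducing subgroups. This writes (6), in the Grothendieck group, as a sum of induced terms. In each term the two segments are shifted by dominant weights with entries in $\{0,\pm1\}$.

To remove the entry $A+j+1$, the first shift must be $(-1^a)$. To remove $-(A+j+1)$, the second must be $(1^a)$. This requires $i\ge a$. For $i=a$ it leaves exactly one term, the irreducible representation $\pi^{GL}_{\psi'(j)}$. Its twisted character is determined up to sign, which proves the claim.

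For (b), apply the same analysis to $\psi'(j)$ with $i=1$. A dominant shift of a segment keeps its entries distinct. So the $a$ large coordinates are distinct in every constituent of $\Pi_{\psi(j)}\otimes W_{\mathbb C}$. By positivity, the same holds for $\pi\otimes W_{\mathbb C}$. The translation to a wall of $\mathfrak{gl}_a$ is the component of $\pi\otimes W_{\mathbb C}$ in which two large coordinates coincide, so it vanishes. $\square$

**6.3. The very regular case.** Fix a large $j$, and put $\Lambda=(A+j,\dots,B+j)$. For $p+q=a$, let $\mathcal R_{p,q}$ denote cohomological induction from the Levi subgroup $U(p,q)\times G_0$. For $\tilde G_n$ we have $G_0=\tilde G_{n-a}$. For an orthogonal group, $G_0$ is an orthogonal group of rank smaller by $a$. All these inductions are in the good range.

Every $\pi\in\Pi_{\psi(j)}$ is unitary, so its Langlands exponents are bounded independently of $j$. Its $L$-parameter therefore cannot pair a large coordinate with a small one, or attach a large coordinate to a character. Hence $\pi=\mathcal R_{p,q}(\xi\boxtimes Z)$ with $\xi$ and $Z$ irreducible [KV95, Chapters VIII and XI].

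By Lemma 6.2.1(b), the $\tau$-invariant of $\xi$ contains all simple roots. So $\xi$ is finite-dimensional, and its infinitesimal character shows that it is a character, determined by $(p,q)$. Consequently the localization of $\pi$ descends to $Y$. In other words,
$$I_j\text{ annihilates every member of }\Pi_{\psi(j)}.\tag{7}$$

For the orthogonal group we use the following theorem.

**Theorem 6.3.1** (Moeglin–Renard [MR20]). *Let $\psi=\delta_t\boxtimes S_a\oplus\psi_0$ be a parameter of good parity for $H_n$, with $t$ large relative to $\psi_0$. The packet of $\psi$ is the sum over $p+q=a$ of the $\mathcal R_{p,q}(\xi_{p,q}\boxtimes\,\cdot\,)$, applied to the packets of $\psi_0\otimes\mathrm{sgn}^e$ for the groups $G_0$. Here the $\xi_{p,q}$ are characters, and $e\in\{0,1\}$ is independent of $\psi_0$. Correspondingly,*
$$S\Theta_\psi=\sum_{p+q=a}\pm\mathcal R_{p,q}(\xi_{p,q}\boxtimes S_{p,q}),$$
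*and $S_{p,q}=S\Theta_{\psi_0\otimes\mathrm{sgn}^e}$ for the unique $(p,q)$ such that $G_0$ is split.*

We recover $Z$ from the character of $\mathcal R_{p,q}(\xi\boxtimes Z)$ as follows. Let $t_\theta$, $\theta\in\mathbb R^a$, parametrize the diagonal torus of $U(p,q)$. For regular $g_0\in G_0$ with eigenvalue pairs $z^{\pm1}$, put
$$P_{g_0}(\theta_i)=\prod_z(2\cos\theta_i-z-z^{-1}),$$
$$\varepsilon(\theta,g_0)=\mathrm{sgn}\Big(\prod_iu(\theta_i)P_{g_0}(\theta_i)\prod_{i<l}(\cos\theta_i-\cos\theta_l)\Big).$$
Here $u(\theta)=\sin\theta$ for the metaplectic group, and $u(\theta)=\sin(\theta/2)$ for orthogonal groups.

Up to a constant, $\varepsilon$ is the phase of the factors of the Weyl denominator that involve $\theta$. None of the corresponding roots is real. So by Harish-Chandra's regularity theorem, $\varepsilon(\theta,g_0)\Theta^\natural(t_\theta g_0)$ is a trigonometric polynomial in $\theta$. Up to sign, its frequencies are coordinates of the infinitesimal character.

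Let $C_{p,q}(\Theta)(g_0)$ be the coefficient of $e^{i\langle\Lambda,\theta\rangle}$ in this polynomial. It computes the Euler characteristic of the corresponding part of the $\mathfrak u$-cohomology [Vog79, §8]. In the good range this gives
$$C_{p,q}\big(\mathcal R_{p',q'}(\xi\boxtimes Z)\big)=\begin{cases}c\,Z^\natural&\text{if }(p',q')=(p,q),\\0&\text{otherwise,}\end{cases}\tag{8}$$
for a constant $c$ with $|c|=1$.

**Lemma 6.3.2.** *For large $j$, there is $\psi_1\in\{\psi_0,\psi_0\otimes\mathrm{sgn}\}$ such that $\mu_{\psi(j)}(\mathcal R_{p,q}(\xi\boxtimes Z))=\mu_{\psi_1}(Z)$ for all $p$, $q$ and $Z$.*

*Proof.* We apply $C_{p,q}$ to (5), with $S=S\Theta_{\psi'(j)}\otimes S\Theta_{\psi''}$. Over $\mathbb R$, the transfer factor of [Li11] is
$$\Delta(\gamma,\tilde\delta)=\Omega(-\tilde\delta')\,\Omega(\tilde\delta'')\prod_y\mathrm{sgn}\Big(\det(1+\delta')\prod_z(z+z^{-1}-y-y^{-1})\Big).$$
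Here $\Omega$ is the phase of the character of the Weil representation. The index $z$ runs over the eigenvalue pairs of $\delta'$, and $y$ runs over the eigenvalue pairs of $\delta''$ on the unit circle.

The function $\Omega$ is multiplicative in orthogonal sums. Up to constants, $\Omega(t_\theta)=\prod_i\mathrm{sgn}\sin(\theta_i/2)$ and $\Omega(-t_\theta)=\prod_i\mathrm{sgn}\cos(\theta_i/2)$.

Take $\tilde\delta=t_\theta\tilde\delta_0$. A term of (5) assigns a set $I$ of the angles to $\delta'$ and the complementary set $J$ to $\delta''$. It also involves an element $\gamma_0=(\gamma_0',\gamma_0'')$ matching $\delta_0$.

The factors $\Omega$ turn $\mathrm{sgn}\sin\theta_i$ into $\mathrm{sgn}\sin(\theta_i/2)$ for $i\in I$, and into $\mathrm{sgn}\cos(\theta_i/2)$ for $i\in J$. The product over $y$ cancels the factors of $\varepsilon$ that mix $\delta'$ with $\delta''$, up to signs independent of $\theta$. Hence
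$$\varepsilon(\theta,\delta_0)\,\Delta(\gamma,\tilde\delta)=\kappa\cdot\varepsilon(\theta_I,\gamma_0')\,\varepsilon(\theta_J+\pi,\gamma_0''),$$
where $\kappa$ is independent of $\theta$, and the signs on the right are those of the orthogonal groups.

If $J\neq\emptyset$, the frequencies in $\theta_J$ come from $\psi''$. They are small, so the term does not contribute to $C_{p,q}$.

If $J=\emptyset$, the only uncancelled factors come from the real eigenvalue pairs $y$ of $\delta_0''$, each of which contributes $\mathrm{sgn}(-y)^a$. The product of the $\mathrm{sgn}(-y)$ is the sign $\mathrm{sgn}(\gamma_0'')$ of the spinor norm. So
$$\kappa=c_0\,\Delta(\gamma_0,\tilde\delta_0)\,\mathrm{sgn}(\gamma_0'')^a,$$
where $c_0$ is a constant of absolute value $1$.

By Theorem 6.3.1 and (8), the coefficient of $e^{i\langle\Lambda,\theta\rangle}$ for $S\Theta_{\psi'(j)}$ is a unimodular multiple of $S\Theta^\natural_{\psi_0'\otimes\mathrm{sgn}^e}(\gamma_0')$. By stability, it does not matter which torus in the stable class is used to compute it. We conclude that
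$$C_{p,q}(\mathrm{Trans}\,S)=c_1\,\mathrm{Trans}\big(S\Theta_{\psi_0'\otimes\mathrm{sgn}^e}\otimes S\Theta_{\psi''\otimes\mathrm{sgn}^a}\big)^\natural,\qquad|c_1|=1.$$

The parameter $\psi_0^{od}$ is a sum of blocks $\delta_t\boxtimes S_b$, so it is unchanged by twisting with $\mathrm{sgn}$. The two parameters on the right are therefore the odd and even parts of $\psi_0$ or of $\psi_0\otimes\mathrm{sgn}$, in some order. Now compare absolute values of coefficients, using (1) and (8). $\square$

*Proof of Proposition 6.0.1.* For large $j$, the packet $\Pi_{\psi(j)}$ is multiplicity free by Lemma 6.3.2, and is annihilated by $I_j$ by (7). By Lemmas 6.1.1 and 6.2.1(a), both properties pass from $j+1$ to $j$. So they hold for $j=0$. $\square$

## 7. PROOF OF MULTIPLICITY ONE

**7.1. Good parity.** We show that $\Pi_\psi$ is multiplicity free for $\tilde G_n(\mathbb R)$ when $\psi$ has good parity. We use induction on $n$, the case $n=0$ being trivial. Let $A$ be the largest coordinate of $\psi$. There are three cases.

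*Case 1: $\psi$ contains a block $\delta_t\boxtimes S_a$, $t\geq 0$, with top $A$.* Proposition 6.0.1 applies.

Otherwise, the blocks with top $A$ are all copies of a single $\chi\boxtimes S_b$.

*Case 2: there is one copy.* Proposition 5.2.1 applies.

*Case 3: there are at least two copies.* Write $\psi=2(\chi\boxtimes S_b)\oplus\psi_2$ and $\chi'=\chi\,\mathrm{sgn}$. Put
$$\psi^*=\psi\oplus2(\chi'\boxtimes S_b)=2(\delta_0\boxtimes S_b)\oplus\psi_2 .$$
The parameters $\psi_2$ and $\psi_2\otimes\mathrm{sgn}$ have rank $n-b$, so their packets are multiplicity free. Two applications of Proposition 6.0.1 show that $\Pi_{\psi^*}$ is multiplicity free.

On the other hand, (1) and compatibility with parabolic induction give $\Pi_{\psi^*}=(\chi'\circ\det_b)\rtimes\Pi_\psi$. A repeated member of $\Pi_\psi$ would give repeated members of $\Pi_{\psi^*}$. So $\Pi_\psi$ is multiplicity free.

**7.2. Proof of the Corollary.** First let $\psi$ be a parameter of good parity for the split group $H_n(\mathbb R)$, and let $\sigma_\infty\in\Pi_\psi$. Take $\Psi$ from Lemma 2.3.1 with $\psi''=0$, and put $\sigma_v=\sigma(\phi_{\Psi_v},1)$ for $v\ne\infty,w$.

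Extend $\sigma$ to $O(V)(\mathbb A)$ trivially on the centre, and lift it to $\tilde G_{n+K}$ with $K$ large. The lift lies in the near equivalence class of the $w$-discrete parameter $\Psi\oplus1\boxtimes S_{2K}$. Applying (2) on both groups, together with Theorem 3.1.1, §7.1 and (P3), we obtain
$$\mu_\psi(\sigma_\infty)=\sum_{\sigma_w}m_{disc}(\sigma)\le\sum_{\sigma_w}m_{disc}(\theta\sigma)\le1 .$$

Next, every $SO(p,q)$ with $p+q$ odd is the factor $G_0$ of a Levi subgroup $U(a,0)\times G_0$ of a split group. By Theorem 6.3.1, cohomological induction in the good range embeds each of its packets of good parity in a packet of the split group. So these packets are multiplicity free too.

Finally, for real orthogonal groups, the induction in (P1) takes distinct members of a packet of good parity to distinct irreducible representations [MR19, MR20]. This proves the Corollary. $\square$

**7.3. End of the proof of the Main Theorem.** Let $\psi$ be any Arthur parameter over $\mathbb R$. By the Corollary, $\Pi_{\psi^+}$ is multiplicity free. By (4), so is $\Pi_\psi$. Together with [JCh26] for $p$-adic fields and [Li24] for $\mathbb C$, this proves (i). Part (ii) is then a restatement of (4). $\square$

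*Remark.* Let $\Psi$ be a discrete parameter of $\tilde G_n$ over any number field, and suppose that all its local components are bounded, as the Ramanujan conjecture predicts. By (i) and §2.2, the $\Psi$-part of the discrete spectrum is multiplicity free.
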